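\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\tilde{\mathbb E}}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\val}{val}

\title{Mixture Models at Instance-Optimal Separation,\\ With and Without Moment Certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}

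\begin{document}
\maketitle

\begin{abstract}
Hopkins and Li showed that a mixture of $k$ distributions on $\R^d$ can be learned in polynomial time at mean separation $k^{O(1/t)}$, provided that the components have Sum of Squares (SoS) certificates for their first $O(t)$ moments. We weaken both hypotheses. For equal mixing weights, our results are as follows.
\begin{itemize}
\item \textbf{Instance-optimal separation:} The minimum distance can be replaced by the local condition $\sum_{j\ne i}\|\mu_i-\mu_j\|^{-t}\le C^{-t}$, in units where the $t$-th moments are at most $1$. For \emph{every} arrangement of the means, this condition is necessary up to the universal constant $C$. In particular, arbitrary sub-Gaussian components whose means have doubling dimension $D$ can be clustered at separation $O(\sqrt D)$, independent of $k$ and $d$, in time $d^{O(D)}k^{O(1)}$.
\item \textbf{No certificates:} For arbitrary components with bounded $t$-th moments, $t$ even, the same holds in polynomial time with $C=O(d^\gamma)$, for any fixed $\gamma>0$. If the covariance of the components is known, $C=O(k^\gamma)$ suffices. Thus separation $O(k^{1/t}d^\gamma)$ is always enough; the previous bound was $k^{2/t}d^{1/4-1/(2t)}$.
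\end{itemize}
Both results come from one algorithm, which solves a packing program over triples of samples.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the two problems studied by Hopkins and Li \cite{HL18}, and mainly the first.
\begin{enumerate}
\item \textbf{Learning separated mixtures:} Given samples from $\sum_{i\le k}\lambda_i\cD_i$, where the unknown distributions $\cD_i$ on $\R^d$ have bounded moments, estimate their means $\mu_i$ and classify the samples.
\item \textbf{Robust mean estimation:} Estimate the mean of one such distribution after an adversary has replaced an $\eps$-fraction of the samples.
\end{enumerate}
The main theorem of \cite{HL18} solves the first problem in polynomial time under two hypotheses. All distances $\Delta_{ij}=\|\mu_i-\mu_j\|$ must be at least $k^{O(1/t)}$. The components must also be \emph{explicitly bounded}, which means that their moment bounds have low-degree SoS proofs.

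Neither hypothesis is forced by the statistics of the problem. A bound that depends only on $k$ is tailored to the regular simplex, in which every component is adjacent to all the others. When the means lie on a curve or a low-dimensional surface, each component has few close neighbors, and far less separation ought to be enough. Certificates, for their part, play no role in identifiability. We ask for the right separation condition for a given arrangement of the means, and for an efficient algorithm that meets it under moment bounds alone.

\subsection{Results}

\paragraph{Mixture models}
In this subsection the weights are equal and $t$ is even. The \emph{relative error} of a classifier is the largest, over $i$, of the probability of a mistake involving label $i$, divided by $\lambda_i$. Suppose that $\E_{\cD_i}\ip{X-\mu_i,u}^t\le1$ for all unit vectors $u$. The quantity that governs the problem is
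\[
 I=\max_i\sum_{j\ne i}\Delta_{ij}^{-t}.
\]

\begin{theorem}[Informal, see Theorem~\ref{thm:main} and Proposition~\ref{prop:lower}]\label{thm:intro1}
There is a universal constant $C$ such that, if the moment bounds have degree-$t$ SoS proofs and $I\le C^{-t}$, an algorithm running in time $d^{O(t)}k^{O(1)}$ finds every mean to within $O(1)$ and classifies with relative error $O(3^tI)$. Conversely, for every choice of the means there are such components for which every classifier has relative error $\Omega(\min(1,I))$.
\end{theorem}

So, for each arrangement, the scale at which the algorithm succeeds is within a universal constant of the scale at which success is possible. The algorithm is given a lower bound on the weights, but neither $k$ nor any distance. It also tolerates a small fraction of adversarial samples.

Since $I\le k\Delta^{-t}$ for $\Delta=\min_{i\neq j}\Delta_{ij}$, Theorem~\ref{thm:intro1} contains the theorem of \cite{HL18}. It is much stronger when the means are spread out. If they have doubling dimension $D$, any sub-Gaussian components can be clustered at separation $O(\sqrt D)$ in time $d^{O(D)}k^{O(1)}$ (Corollary~\ref{cor:subg}). For constant $D$ this is constant separation in polynomial time. The earlier guarantees for this class, and even for Gaussians with unknown covariances $\Sigma_i\preceq\mathrm{Id}$, ask for separation $k^{\Omega(1)}$ in polynomial time and $\Omega(\sqrt{\log k})$ in quasi-polynomial time.

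With $t=O(\log k)$, the condition for sub-Gaussian components becomes $\sum_{j\ne i}e^{-\Delta_{ij}^2/C}\le1/4$. Up to the constants, this is needed even by the Bayes classifier for spherical Gaussians with known means.

Our second result removes the certificates.

\begin{theorem}[Informal, see Corollary~\ref{cor:nocert}]\label{thm:intro2}
Fix an even $t$ and $\gamma>0$, and let the components be arbitrary distributions with $t$-th moments at most $1$. If $I\le(C_{t,\gamma}d^\gamma)^{-t}$, a polynomial-time algorithm classifies with relative error $O(3^tI)$. In particular, separation $O(k^{1/t}d^\gamma)$ suffices. If the average covariance of the components is known, for instance if all covariances are $\mathrm{Id}$, then $d^\gamma$ can be replaced by $k^\gamma$.
\end{theorem}

The exponent $1/t$ is optimal by Theorem~\ref{thm:intro1}. Hence explicit boundedness can be dropped, with an arbitrarily small loss in the exponent, both for identity-covariance components and in the regime $k=d^{\Omega(1)}$ emphasized in \cite{HL18}.

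\paragraph{Robust mean estimation}
The same tools give error $O(d^\gamma\eps^{1-1/t})$ in polynomial time, assuming only bounded $t$-th moments (Theorem~\ref{thm:robust}).

\paragraph{What is not proved}
Ideally Theorem~\ref{thm:intro2} would have no factor $d^\gamma$ even when the covariances are unknown. We do not settle this. For SoS certificates of a fixed degree, some power of $d$ is unavoidable \cite{HT26}, so a different method would be needed. The exponent of the running time in Theorem~\ref{thm:intro2} comes from a compactness argument, and we give no explicit bound on it. Our algorithm handles arbitrary weights, but the lower bound matches it only when the weights are comparable.

\subsection{Related work}

\paragraph{Mixture models}
The separation $k^{1/4}$ of Vempala and Wang \cite{VW02} was improved to $k^\gamma$ in three concurrent papers \cite{HL18,KS17,DKS18}. Steurer and Tiegel \cite{ST21} reduced the running time of the SoS approach. With $t$ certified moments, the separation recorded in \cite{HT26} is $k^{2/t}$. The exponent $1/t$ can also be reached through list decoding (see \cite{DK23} for that approach). What is new in Theorem~\ref{thm:intro1}, to our knowledge, is the dependence on the arrangement in place of $k$. Under bounded covariance alone, separation $O(\sqrt k)$ suffices \cite{DKKLT22,DKLP23}.

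\emph{Spherical Gaussians:} When the noise is known exactly, more can be done. Regev and Vijayaraghavan \cite{RV17} identified the threshold $\sqrt{\log k}$ and also treated low ambient dimension. Polynomial-time algorithms at or near this threshold appear in \cite{LL22,DK24}, and density estimation without separation in \cite{TH26}. These methods deconvolve the noise and do not apply to components of unknown and differing shapes. For those, a cost of $d^{\Omega(1/\gamma)}$ at separation $k^\gamma$ is necessary for statistical query algorithms \cite{DKPZ23}.

\paragraph{Moment certificates}
Certificates with no loss in the dimension exist for Poincar\'e \cite{KS17}, sub-Gaussian \cite{DHPT25} and log-concave \cite{Sto26} distributions. Barriers for general distributions are given in \cite{BBH12,HL19}. The work closest to Theorem~\ref{thm:intro2} is that of Hopkins and Tiegel \cite{HT26}. They certify arbitrary $t$-th moments with a loss of $d^{1/4-1/(2t)}$, deduce clustering at separation $d^{1/4-1/(2t)}k^{2/t}$, and ask whether a loss of $d^\gamma$ is possible. Theorem~\ref{thm:cert}, which we need as a tool, shows that it is.

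\subsection{Organization}
Section~\ref{sec:tech} explains the ideas and Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:moments} collects the facts about moments that both algorithms use. Sections~\ref{sec:mix} and~\ref{sec:robust} treat mixtures and robust estimation. Section~\ref{sec:cert} proves Theorem~\ref{thm:cert}.

\section{Techniques}\label{sec:tech}

\subsection{Identifiability from three points}
The program of \cite{HL18} searches for a pseudodistribution over subsets with bounded moments. We keep only its degree-three part: a weight $W_{xyz}$ for the event that three samples lie in one cluster. As in \cite{DKKPP22}, we bound the moments of differences of samples, so that no variable for the mean is needed. There is a separate moment constraint for each $x$, on the differences $X_y-X_z$ weighted by $W_{xyz}$.

Suppose $x$ comes from component $i$ and $y$ from component $j$. Along the line through the two means, the path
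\[
 \mu_i\to X_x\to X_z\to X_y\to\mu_j
\]
has a step of length at least $\Delta_{ij}/4$. A long outer step is rare by the moment assumption. A long inner step is charged to the constraint of the sample that the step does not involve, and that sample lies in component $i$ or $j$. The weight joining the two components is therefore $O(1/\Delta_{ij})^t$ times \emph{their own size}, whatever the rest of the mixture looks like. Summing over $j$ produces $I$.

\subsection{From identifiability to algorithms}
All constraints are packing constraints, and we maximize the total weight. One may always delete the triples that meet a true cluster and insert that cluster instead. An optimal solution therefore nearly contains the cluster, and a row of $W$ reveals it. Trying all cluster sizes gives a list of candidates. Some of these are assembled from the tails of larger components. We discard a candidate when the tails of those already chosen could account for it.

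\subsection{Certifying arbitrary moments}
We must also show that a true cluster satisfies the SoS relaxation of the moment constraint. Let $M$ be its $t$-th moment tensor. Moment bounds survive tensor powers and projections. As a result, every restriction $T$ of $M^{\otimes m}$ to subspaces of dimensions $D_1,\dots,D_t$ has Frobenius norm at most $\prod_iD_i^{1/4}$. This bounds the value of $T$ on pseudodistributions that are well spread, in the sense that no subspace captures too much of their tensor powers.

An arbitrary pseudodistribution need not be well spread. We measure spread by a scale of norms $N_\beta$ and raise $\beta$ from $0$ to $1/2$ in steps of size $h$. At each step we pass to a subspace on which a tensor power concentrates. The logarithmic loss in value is $h/2$ times the drop in log-dimension. The drops telescope, so the total loss is $d^{O(ht)}$.

\section{Preliminaries}\label{sec:prelim}

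Throughout, $d\ge2$, $t$ is even, and $s$ ranges over the even integers in $[2,t]$. The norm of a vector or tensor is the Euclidean one.

For even $\ell\ge t$, a \emph{degree-$\ell$ pseudoexpectation} is a linear functional $\pE$ on polynomials of degree at most $\ell$ in $v\in\R^d$ such that $\pE1=1$, $\pE p^2\ge0$ and $\pE(\|v\|^2-1)p=0$ whenever the degrees allow. Evaluation at a unit vector is an example. Pseudoexpectations satisfy the Cauchy--Schwarz inequality. Reshaped into a square matrix, $\pE v^{\otimes s}$ is positive semidefinite with trace $1$, so $\|\pE v^{\otimes s}\|\le1$. Likewise every monomial has pseudoexpectation in $[-1,1]$. We write
\[
 q_s(y)=\pE\ip{y,v}^s .
\]
Nonnegative binary forms are sums of squares, so
\begin{equation}\label{eq:tri}
 0\le q_s(y-z)\le2^{s-1}\big(q_s(y)+q_s(z)\big).
\end{equation}

\begin{definition}
A \emph{profile} is a sequence $0<\sigma_2\le\sigma_4\le\dots\le\sigma_t$. A distribution with mean $\mu$ is \emph{$\sigma$-bounded} if $\E\ip{X-\mu,u}^s\le\sigma_s^s$ for all $s$ and all unit $u$. For $\kappa\ge1$, it is \emph{$(\kappa,\ell)$-certified} if in addition $\E\,q_s(X-\mu)\le(\kappa\sigma_s)^s$ for all $s$ and all degree-$\ell$ pseudoexpectations.
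\end{definition}

A $t$-explicitly bounded distribution in the sense of \cite{HL18} is $(1,t)$-certified for $\sigma_s=\sqrt s$. A bound of $1$ on the $t$-th moments alone corresponds to $\sigma_s=1$. By Markov's inequality, $\Pr[\ip{X-\mu,u}\ge r]$ is at most
\[
 \tau_\sigma(r)=\min_s(\sigma_s/r)^s\qquad(\tau_\sigma(0)=\infty).
\]
This function is nonincreasing, and we use the following properties freely:
\begin{equation}\label{eq:tau}
 \tau_\sigma(Lr)\le\frac{\tau_\sigma(r)}{L^2}\ \text{ for }L\ge1,\qquad
 \tau_\sigma(r)\le\frac{\sigma_2^2}{r^2},\qquad
 \tau_\sigma(r)\ge1\ \text{ for }r\le\sigma_2 .
\end{equation}

\begin{definition}
The \emph{overlap} of the mixture $\sum_i\lambda_i\cD_i$ at scale $L$ is
\[
 \theta(L)=\max_i\sum_{j\ne i}\Big(1+\frac{\lambda_j}{\lambda_i}\Big)\tau_\sigma(\Delta_{ij}/L).
\]
Let $X$ be a sample with label $J$. The \emph{relative error} of a classifier $f$ is
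\[
 \max_i\ \lambda_i^{-1}\Pr[\text{exactly one of $J$ and $f(X)$ equals $i$}].
\]
\end{definition}

\section{Capturing empirical moments}\label{sec:moments}

We use two sources of certificates. Call a distribution \emph{sub-Gaussian} if it is $\sigma$-bounded with $\sigma_s=\sqrt s$ for every $t$.

\begin{fact}[\cite{DHPT25}]\label{fact:subg}
There is a universal constant $\kappa_0$ such that, for every sub-Gaussian distribution and every even $s$, the form $(\kappa_0\sqrt s)^s\|v\|^s-\E\ip{X-\mu,v}^s$ is a sum of squares. So the distribution is $(\kappa_0,t)$-certified for every $t$.
\end{fact}

\begin{theorem}\label{thm:cert}
For every even $t$ and every $\gamma>0$ there is an $\ell$ with the following property. If a random vector $Y\in\R^d$ satisfies $\E\ip{Y,u}^t\le\|u\|^t$ for all $u$, then $\E\,q_t(Y)\le\ell d^\gamma$ for every degree-$\ell$ pseudoexpectation.
\end{theorem}

The proof is in Section~\ref{sec:cert}. Applying the theorem to each order $s$ shows that every $\sigma$-bounded distribution is $(\ell d^\gamma,\ell)$-certified for some $\ell=\ell(t,\gamma)$. The next lemma transfers certificates to samples without using any further moments.

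\begin{lemma}\label{lem:conc}
Let $X$ have a $(\kappa,\ell)$-certified distribution. For $0<\zeta<1$, put $R=\sqrt d\min_s\sigma_s\zeta^{-1/s}$ and $Y=(X-\mu)\mathbf 1\{\|X-\mu\|\le R\}$. Then $\Pr[\|X-\mu\|>R]\le\zeta$. Moreover, except with probability $td^t/(N\zeta^2)$, independent copies $Y_1,\dots,Y_N$ satisfy $\frac1N\sum_xq_s(Y_x)\le2(\kappa\sigma_s)^s$ for all $s$ and all degree-$\ell$ pseudoexpectations.
\end{lemma}

\begin{proof}
Minkowski's inequality gives $\E\|X-\mu\|^s\le d^{s/2}\sigma_s^s$, and the first claim follows. The tensor $H_s=\frac1N\sum_xY_x^{\otimes s}-\E Y^{\otimes s}$ has $\E\|H_s\|^2\le R^{2s}/N\le d^s\sigma_s^{2s}/(N\zeta^2)$. So $\|H_s\|\le\sigma_s^s$ for all $s$ with the stated probability. In that case
$\frac1N\sum_xq_s(Y_x)=\E\,q_s(Y)+\ip{H_s,\pE v^{\otimes s}}\le(\kappa\sigma_s)^s+\sigma_s^s$.
\end{proof}

From now on we put
\[
 K_s=2\kappa\sigma_s,\qquad K=K_2,\qquad\tau(r)=\min_s(K_s/r)^s=\tau_\sigma(r/2\kappa).
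\]
The function $\tau$ obeys \eqref{eq:tau} with $K$ in place of $\sigma_2$. For $F\subseteq[n]$, let $c_F$ be the mean of $(X_y)_{y\in F}$. Our last lemma turns dense weights on pairs into a set with bounded moments.

\begin{lemma}\label{lem:dense}
Let $A\in[0,1]^{n\times n}$ and a unit vector $u$ satisfy $\sum_{y,z}A_{yz}\ip{X_y-X_z,u}^s\le m^2(2K_s)^s$. Suppose that $|G|\le5m/4$, that $|F|\ge m/2$, and that $\sum_{z\in G}A_{yz}\ge3m/4$ for all $y\in F$. Then
\[
 \frac1{|F|}\sum_{y\in F}\ip{X_y-c_F,u}^s\le(12K_s)^s .
\]
\end{lemma}

\begin{proof}
Write $b_{yz}=\ip{X_y-X_z,u}^s$, so that $b_{yy'}\le2^{s-1}(b_{yz}+b_{y'z})$. For $y,y'\in F$ we have $\sum_{z\in G}\min(A_{yz},A_{y'z})\ge3m/2-|G|\ge m/4$. Hence
\[
 \frac m4\sum_{y,y'\in F}b_{yy'}\le2^{s}|F|\sum_{y,z}A_{yz}b_{yz}\le|F|m^2(4K_s)^s .
\]
The average of $b_{yy'}$ over $F\times F$ is thus at most $8(4K_s)^s\le(12K_s)^s$. Apply Jensen's inequality in $y'$.
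\end{proof}

\section{Mixture models: algorithm and analysis}\label{sec:mix}

\begin{theorem}[Main theorem]\label{thm:main}
Let $\cD_1,\dots,\cD_k$ be $(\kappa,\ell)$-certified for a profile $\sigma$, let all weights be at least $\alpha$, and suppose that
\[
 \theta(4000\kappa)\le1 .
\]
Draw $n\ge Ctd^t\alpha^{-4}$ samples, where $C$ is a universal constant, and let an adversary replace at most $10^{-4}\alpha n$ of them. Given the samples and $\sigma,\kappa,\ell,\alpha$, Algorithm~\ref{alg:main} runs in time $\poly(n,d^\ell)$. With probability at least $0.99$ it returns exactly $k$ centers $c_1,\dots,c_k$, and after relabeling:
\begin{enumerate}
\item $\|c_i-\mu_i\|\le80\kappa\sigma_2$ for all $i$.
\item The nearest-center classifier $f$ has relative error at most $\theta(3)$.
\item For all $i$,
\[
 \big\|\E[X\mid f(X)=i]-\mu_i\big\|\le8\sigma_t\sum_{j\ne i}\Big(1+\frac{\lambda_j}{\lambda_i}\Big)\Big(\frac{3\sigma_t}{\Delta_{ij}}\Big)^{t-1}.
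\]
These conditional means can be estimated to within $\xi\sigma_2$ by averaging $\poly(d/\alpha\xi)$ fresh samples.
\end{enumerate}
\end{theorem}

Since $\theta(L)\le(2/\alpha)(L\sigma_t/\Delta)^t$, the hypothesis holds whenever $\Delta\ge8000\kappa\sigma_t\alpha^{-1/t}$. For equal weights and explicitly bounded components, the bound in item~3 is at most $2^{O(t)}k\,t^{t/2}/\Delta^{t-1}$. This is the error bound in the main theorem of \cite{HL18}, with $k$ in place of $k^{O(1)}$.

\subsection{Algorithm}

For an integer $m$, the program $P_m$ has variables $W_{xyz}$ for $x,y,z\in[n]$, invariant under permuting the indices. It maximizes $\sum_{x,y,z}W_{xyz}$ subject to
\[
 0\le W_{xyz}\le\frac1{m^2},\qquad
 \sum_{y,z}W_{xyz}\le1,\qquad
 \sum_{y,z}W_{xyz}\,q_s(X_y-X_z)\le(2K_s)^s .
\]
The last two constraints are imposed for every $x$, and the last for every $s$ and every degree-$\ell$ pseudoexpectation.

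\begin{algorithm}\label{alg:main}
Put $n_0=\alpha n/2$.
\begin{enumerate}
\item For each integer $m\in[n_0,n]$, solve $P_m$. For each $x\in[n]$, put $A_{yz}=m^2W_{xyz}$ and
\[
 G=\Big\{y:\sum_zA_{yz}\ge\frac m2\Big\},\qquad
 F=\Big\{y\in G:\sum_{z\in G}A_{yz}\ge\frac{3m}4\Big\}.
\]
Record $F$ as a \emph{candidate} if $|G|\le5m/4$ and $|F|\ge m/2$.
\item Scan the candidates in order of nonincreasing size. \emph{Select} $F$ if
\begin{equation}\label{eq:select}
 |F|>\sum_{F'\text{ already selected}}|F'|\;\tau\big(\|c_F-c_{F'}\|/300\big).
\end{equation}
\item Return $c_F$ for each selected $F$.
\end{enumerate}
\end{algorithm}

\begin{remark}[Running time]
Checking the moment constraints is a semidefinite program of size $d^{O(\ell)}$. So the ellipsoid method solves $P_m$ to high accuracy in time polynomial in $n$, $d^\ell$ and the bit length. A nearly feasible point can be scaled down slightly to a feasible one. We use only that $W$ is feasible and has value within $10^{-3}$ of the optimum.
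\end{remark}

\subsection{Proof of main theorem}

\paragraph{Deterministic conditions}
Put $\eta=10^{-3}$. We analyze the algorithm assuming that $[n]$ splits into sets $S_1,\dots,S_k,O$, with $n_i=|S_i|$, such that:
\begin{enumerate}
\item[(D1)] $n_i\ge n_0$ for all $i$, and $|O|\le\eta n_0$.
\item[(D2)] $\sum_{x\in S_i}q_s(X_x-\mu_i)\le n_iK_s^s$ for all $i$, all $s$ and all degree-$\ell$ pseudoexpectations.
\item[(D3)] $\sum_{j\ne i}(n_i+n_j)\,\tau(\Delta_{ij}/1000)\le n_i$ for all $i$.
\end{enumerate}
By \eqref{eq:tau}, condition (D3) implies $\Delta_{ij}>1000K$.

\begin{lemma}\label{lem:exist}
Under (D1)--(D3), for each $i$ there is a candidate $F_i$ with $|F_i\cap S_i|\ge0.94n_i$ and $|F_i|\le1.02n_i$.
\end{lemma}

\begin{lemma}\label{lem:select}
Under (D1)--(D3), exactly $k$ candidates are selected, and each $\mu_i$ is within $40K$ of the mean of one of them.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
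Apply Lemma~\ref{lem:conc} to each component with $\zeta=10^{-7}\alpha$. Let $S_i$ consist of the samples from $\cD_i$ that lie within $R$ of $\mu_i$ and were not replaced, and let $O$ be the rest. For $C$ large, the following hold together with probability $0.99$. Each component yields between $0.9\lambda_in$ and $1.1\lambda_in$ samples. At most $10^{-4}\alpha n$ samples are farther than $R$ from their mean, by Markov's inequality. The conclusion of Lemma~\ref{lem:conc} holds for each of the $k\le1/\alpha$ components.

Then $\lambda_in/2\le n_i\le2\lambda_in$, and (D1) holds. Each $S_i$ retains at least half of the samples of its component and $4(\kappa\sigma_s)^s\le K_s^s$, so (D2) holds. The left side of (D3) is at most $2n\lambda_i\theta(2000\kappa)\le n\lambda_i/2\le n_i$. Lemma~\ref{lem:select} now gives item~1.

The other items use only that $\|c_i-\mu_i\|\le\Delta/50$, which holds because $\Delta>4000\kappa\sigma_2$. If $X\sim\cD_i$ has $f(X)=j\ne i$, then the unit vector $u$ along $c_j-c_i$ satisfies
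\[
 \ip{X-\mu_i,u}\ge\tfrac12\|c_j-c_i\|-\|c_i-\mu_i\|\ge\Delta_{ij}/3 .
\]
This has probability at most $\tau_\sigma(\Delta_{ij}/3)$. Summing gives item~2, and also $\Pr[f(X)=i]\ge\lambda_i/2$.

By H\"older's inequality, an event $\mathcal E$ of probability $p$ under $\cD_j$ has $\|\E(X-\mu_j)\mathbf 1_{\mathcal E}\|\le\sigma_tp^{1-1/t}$. Put $b_j=\sigma_t(3\sigma_t/\Delta_{ij})^{t-1}$ and consider $\E(X-\mu_i)\mathbf 1\{f(X)=i\}$. Component $i$ contributes at most $\lambda_i\sum_{j\ne i}b_j$ in norm, through the mass it loses. Component $j\ne i$ contributes at most $\lambda_j\big(b_j+\Delta_{ij}(3\sigma_t/\Delta_{ij})^t\big)=4\lambda_jb_j$. Dividing by $\lambda_i/2$ gives the bound in item~3. Finally,
\[
 \E\|X-\mu_i\|^2\mathbf 1\{f(X)=i\}\le2d\sigma_2^2+2\sum_{j\ne i}\lambda_j\Delta_{ij}^2(3\sigma_2/\Delta_{ij})^2\le20d\sigma_2^2 ,
\]
so Chebyshev's inequality gives the claim about fresh samples.
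\end{proof}

\subsection{Identifiability}

\begin{lemma}\label{lem:leak}
Under (D2), every feasible point of $P_m$ satisfies, for $i\ne j$,
\[
 \sum_{x\in S_i}\sum_{y\in S_j}\sum_{z\in[n]}W_{xyz}\le2(n_i+n_j)\,\tau(\Delta_{ij}/8).
\]
\end{lemma}

\begin{proof}
Let $u=(\mu_j-\mu_i)/\Delta_{ij}$. The four numbers
\[
 \ip{X_x-\mu_i,u},\qquad\ip{X_z-X_x,u},\qquad\ip{X_y-X_z,u},\qquad\ip{\mu_j-X_y,u}
\]
sum to $\Delta_{ij}$, so one of them is at least $\Delta_{ij}/4$. Recall that evaluation at $u$ is a pseudoexpectation.

By (D2), the first number is this large for at most $n_i\tau(\Delta_{ij}/4)$ indices $x\in S_i$, and each $x$ carries weight at most $1$. In the same way, the fourth accounts for weight at most $n_j\tau(\Delta_{ij}/4)$. For each fixed $y\in S_j$, the moment constraint at $y$ shows that the pairs $(x,z)$ for which the second number is this large have weight at most $\min_s(8K_s/\Delta_{ij})^s=\tau(\Delta_{ij}/8)$. The third is bounded likewise, using the constraint at each $x\in S_i$.
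\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exist}]
Write $S=S_i$, and let $W$ be the computed solution of $P_m$ for $m=n_i$. By Lemma~\ref{lem:leak}, (D3) and (D1),
\[
 \sum_{x\in S}\sum_{y\notin S}\sum_zW_{xyz}\le2(8/1000)^2m+|O|\le2\eta m .
\]
If an ordered triple meets both $S$ and its complement, one of its three cyclic shifts starts with an index in $S$ followed by one outside. So these triples have total weight at most $6\eta m$.

Change $W$ by setting it to $0$ on all triples that meet $S$, and then to $1/m^2$ on $S^3$. The constraints at $x\notin S$ still hold, because their left sides only decrease. Those at $x\in S$ hold by (D2) and \eqref{eq:tri}. The new weight on $S^3$ is $m$. By near-optimality, $W$ gave weight at least $m-10^{-3}$ to the triples meeting $S$, and hence at least $(1-7\eta)m$ to $S^3$.

Choose $x\in S$ with $\sum_{y,z\in S}W_{xyz}\ge1-7\eta$, and form $A,G,F$ for this $x$. Then
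\[
 \sum_{y,z\in S}(1-A_{yz})\le7\eta m^2,\qquad\sum_{y\notin S}\sum_zA_{yz}\le7\eta m^2 .
\]
The second inequality gives $|G\setminus S|\le14\eta m$, so $|F|\le|G|\le1.02m$. By the first, all but $56\eta m$ indices $y\in S$ have $\sum_{z\in S}A_{yz}\ge7m/8$. These indices lie in $G$. They also lie in $F$, since $7m/8-56\eta m\ge3m/4$. Thus $|F\cap S|\ge0.94m$, and $F$ is a candidate.
\end{proof}

This proof uses (D3) only at the index $i$. A component that satisfies its own condition therefore appears among the candidates even if the other components overlap one another.

\subsection{Rounding}

Let $F$ be any candidate and put $r_j=\|c_F-\mu_j\|$. Along the line through $c_F$ and $\mu_j$, each point of $F\cap S_j$ is at distance at least $r_j/2$ from one of the two. So (D2) and Lemma~\ref{lem:dense} give
\begin{equation}\label{eq:meet}
 |F\cap S_j|\le(n_j+|F|)\,\tau(r_j/24)\le(n_j+|F|)(24K/r_j)^2 .
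\end{equation}
For $F=F_j$ this reads $0.94\le2.02(24K/r_j)^2$, so $\|c_{F_j}-\mu_j\|\le40K$.

\begin{proof}[Proof of Lemma~\ref{lem:select}]
During the scan we match the selected candidates to distinct components, keeping two invariants.
\begin{enumerate}
\item[(I1)] If $F'$ is matched to $j$, then $\|c_{F'}-\mu_j\|\le40K$ and $0.9n_j\le|F'|\le2n_j$.
\item[(I2)] If $F_j$ has been scanned, then $j$ is matched.
\end{enumerate}
At the end of the scan these give the lemma. Let $F$ be the next candidate.

\emph{Suppose $F$ is selected.} We find an unmatched component for it. Let $F'$ be matched to $j$. Since $|F'|\ge|F|$, condition \eqref{eq:select} forces $\|c_F-c_{F'}\|>300K$, and so $r_j\ge\|c_F-c_{F'}\|/2$. By \eqref{eq:meet},
\[
 |F\cap S_j|\le3|F'|\,\tau\big(\|c_F-c_{F'}\|/48\big)\le3(48/300)^2\,|F'|\,\tau\big(\|c_F-c_{F'}\|/300\big).
\]
By \eqref{eq:select}, the matched components together contain at most $0.08|F|$ points of $F$. The set $O$ contains at most $\eta n_0\le0.002|F|$. So some component is unmatched. Let $i$ be the unmatched component with the smallest $r_i$.

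By (I2), every unmatched $j$ has $0.94n_j\le|F_j|\le|F|$, so $n_j\le1.1|F|$. If moreover $j\ne i$, then $r_j\ge\Delta_{ij}/2$. By \eqref{eq:meet} and (D3), the unmatched components other than $i$ contain at most
\[
 3|F|\sum_{j\ne i}\tau(\Delta_{ij}/48)\le3(48/1000)^2|F|\le0.01|F|
\]
points of $F$. Therefore $|F\cap S_i|\ge0.9|F|$, and $0.9n_i\le|F|\le2n_i$. Now \eqref{eq:meet} gives $0.9\le2.1(24K/r_i)^2$, so $r_i\le40K$. Matching $F$ to $i$ preserves (I1).

\emph{Suppose $F=F_i$ and $i$ is unmatched.} If $F'$ is matched to $j$, then $\|c_F-c_{F'}\|\ge\Delta_{ij}-80K\ge\Delta_{ij}/2$. The right side of \eqref{eq:select} is therefore at most
\[
 \sum_{j\ne i}2n_j\,\tau(\Delta_{ij}/600)\le2(0.6)^2n_i<|F| .
\]
So $F$ is selected. It is matched to a component whose mean is within $40K$ of $c_F$, and $i$ is the only such component. This preserves (I2).
\end{proof}

\subsection{Consequences}

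\begin{corollary}[Sub-Gaussian components]\label{cor:subg}
There is a universal constant $C$ such that, for arbitrary sub-Gaussian components with weights at least $\alpha$, the conclusions of Theorem~\ref{thm:main} hold with $\kappa=\kappa_0$ in each of the following cases.
\begin{enumerate}
\item The weights are equal, the set of means has doubling dimension at most $D\ge1$, and $\Delta\ge C\sqrt D$. The running time is $d^{O(D)}k^{O(1)}$.
\item $\sum_{j\ne i}(1+\lambda_j/\lambda_i)e^{-\Delta_{ij}^2/C}\le1/2$ for all $i$. The running time is $d^{O(\log(2/\alpha))}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Fact~\ref{fact:subg} it suffices to check that $\theta(L)\le1$ for $L=4000\kappa_0$.

In case~1, let $t$ be the least even integer with $t\ge D+1$. For $r\ge1$, at most $(4r)^D$ means lie within $r\Delta$ of $\mu_i$. Summing over dyadic shells gives
\[
 \sum_{j\ne i}\Delta_{ij}^{-t}\le\sum_{a\ge0}2^{(a+3)D}(2^a\Delta)^{-t}\le2\cdot8^D\Delta^{-t},
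\]
so $\theta(L)\le(8L\sqrt t/\Delta)^t$.

In case~2, let $t$ be the least even integer with $2^t\ge4/\alpha$. For $r^2\ge8$, the largest even $s\le\min(t,r^2/4)$ shows that $\tau_\sigma(r)\le2^{-t}+2^{-r^2/8}$. For large $C$ the hypothesis ensures that this applies to $r=\Delta_{ij}/L$, and each of the two terms contributes at most $1/2$ to $\theta(L)$.
\end{proof}

\begin{corollary}[No certificates]\label{cor:nocert}
For every even $t\ge4$ and every $\gamma>0$ there is a constant $C'$ with the following property. Let the components have $t$-th moments at most $1$ and weights at least $\alpha$, and take $\sigma_s=1$. Assume that either
\begin{enumerate}
\item $\theta(C'd^\gamma)\le1$, or
\item $\theta(C'k^\gamma)\le1$, and $k$ and $\bar\Sigma=\sum_i\lambda_i\mathrm{Cov}(\cD_i)$ are known.
\end{enumerate}
Then in time $(d/\alpha)^{C'}$, with probability $0.98$, one can find centers for which items~2 and~3 of Theorem~\ref{thm:main} hold.
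\end{corollary}

\begin{proof}
Case~1 follows from Theorems~\ref{thm:cert} and~\ref{thm:main}.

In case~2 we may assume $2\le k<d$. Draw a first batch of $n$ samples, and let $\hat\lambda_i$ and $\hat\mu_i$ be the empirical weights and means of the components. Then
\[
 \frac1n\sum_xX_xX_x^\top-\bar\Sigma=\sum_i\hat\lambda_i\hat\mu_i\hat\mu_i^\top+H,
\]
where $H$ is the pooled empirical covariance minus $\bar\Sigma$. Fourth moments are bounded, so for $n=\poly(d/\alpha)$ Chebyshev's inequality gives, with probability $0.99$, that $\|H\|_{\rm op}\le\alpha/16$, $\hat\lambda_i\ge\alpha/2$ and $\|\hat\mu_i-\mu_i\|\le1/2$ for all $i$.

Let $P$ project onto the top $k$ eigenvectors of the left side. The remaining eigenvalues are at most $\|H\|_{\rm op}$, so $\hat\lambda_i\|\hat\mu_i-P\hat\mu_i\|^2\le2\|H\|_{\rm op}$. Hence $\|\mu_i-P\mu_i\|\le1$.

The projected components live in dimension $k$, so they are $(\kappa,\ell)$-certified with $\kappa=\ell k^\gamma$. Take $C'\ge8000\ell$. Then $\Delta>8000\kappa$, projection shrinks each $\Delta_{ij}$ by a factor of at most $2$, and Theorem~\ref{thm:main} applies to fresh projected samples. It returns centers within $80\kappa+1\le\Delta/50$ of the original means, which is all that items~2 and~3 require.
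\end{proof}

\subsection{Optimality for every arrangement}

\begin{proposition}\label{prop:lower}
Fix any means and any profile, and let the weights be equal.
\begin{enumerate}
\item There are $(1,t)$-certified components with these means for which every classifier has relative error at least $\frac14\min(1,\theta(1))$.
\item For the components $\mathcal N(\mu_j,\mathrm{Id})$, every classifier has relative error at least\\ $\frac12\min\big(1,\max_i\sum_{j\ne i}e^{-\Delta_{ij}^2/2}\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For item~1, let $i$ attain the maximum in $\theta(1)$, and let $\cD_i$ be the point mass at $\mu_i$. For $j\ne i$, put $p_j=\min(1,\tau_\sigma(\Delta_{ij}))$. Let $\cD_j$ give mass $p_j/2$ to each of $\mu_i$ and $2\mu_j-\mu_i$, and the rest to $\mu_j$. Its $s$-th moment form is $p_j\ip{\mu_i-\mu_j,v}^s$. This has pseudoexpectation at most $p_j\Delta_{ij}^s\le\sigma_s^s$, so $\cD_j$ is $(1,t)$-certified. A classifier that does not give the point $\mu_i$ the label $i$ has relative error at least $1$. One that does has relative error at least $\frac12\sum_jp_j\ge\frac12\min(1,\theta(1)/2)$.

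For item~2, fix $i$. At the point $\mu_i+g$, the total density of the other components divided by that of component $i$ is
\[
 \Lambda(g)=\sum_{j\ne i}\exp\big(\ip{g,\mu_j-\mu_i}-\Delta_{ij}^2/2\big).
\]
Every classifier has relative error at least $\E\min(1,\Lambda(g))$ for $g\sim\mathcal N(0,\mathrm{Id})$. Now use the symmetry of $g$ and the inequality $\Lambda(g)+\Lambda(-g)\ge2\Lambda(0)$.
\end{proof}

\section{Robust estimation: algorithm and analysis}\label{sec:robust}

Deriving robust estimators from certificates is standard \cite{HL18,KS17}. We include a short proof that fits our definitions.

\begin{theorem}\label{thm:robust}
Fix an even $t$ and $\gamma>0$, and let $0<\eps\le0.01$. Let $\cD$ have mean $\mu$ and $t$-th moments at most $1$. Given $n\ge Ctd^t/\eps^2$ samples, of which an adversary has replaced at most $\eps n$, a polynomial-time algorithm estimates $\mu$ to within $O_{t,\gamma}(d^\gamma\eps^{1-1/t})$ with probability $0.99$.
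\end{theorem}

\begin{proof}
Take $\sigma_s=1$ and $\kappa=\ell d^\gamma$ as in Theorem~\ref{thm:cert}. Apply Lemma~\ref{lem:conc} with $\zeta=\eps/1000$, and let $S$ consist of the samples that were neither truncated nor replaced. With probability $0.99$, the conclusion of the lemma holds, $|S|\ge(1-2\eps)n$, and $\frac1n\sum_xY_x$ is within $\eps$ of $\E Y$. We also have $\|\E Y\|\le\zeta^{1-1/t}$.

By H\"older's inequality, deleting an $O(\eps)$-fraction of a set whose $t$-th moments are $O(K)^t$ moves its mean by $O(K\eps^{1-1/t})$. Applied to the $Y_x$, this gives $\|c_S-\mu\|=O(K\eps^{1-1/t})$.

The algorithm maximizes $\sum_{y,z}A_{yz}$ over $A\in[0,1]^{n\times n}$, subject to $\sum_{y,z}A_{yz}q_t(X_y-X_z)\le n^2(2K)^t$ for all degree-$\ell$ pseudoexpectations. The indicator of $S\times S$ is feasible, so it finds a solution of value at least $(1-5\eps)n^2$. It returns $c_F$, where $F$ is the set of rows with sum at least $3n/4$. Then $|F|\ge(1-20\eps)n$. Lemma~\ref{lem:dense} with $m=n$ and $G=[n]$ bounds the $t$-th moments of $F$ by $(12K)^t$. So both $c_F$ and $c_S$ are within $O(K\eps^{1-1/t})$ of $c_{F\cap S}$.
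\end{proof}

\section{Certifying the moments of arbitrary distributions}\label{sec:cert}

This section proves Theorem~\ref{thm:cert}.

\subsection{Tensor powers}

Let $Y$ be as in the theorem, and let $\mathbf Y=Y_1\otimes\dots\otimes Y_m$ be a product of independent copies. The first part of the next lemma is the classical multiplicativity of hypercontractive norms (see \cite{BBH12}). The second extends the estimate behind the spectral $d^{1/4}$-approximation discussed in \cite{HT26}.

\begin{lemma}\label{lem:tensor}
We have $\E\ip{\mathbf Y,U}^t\le\|U\|^t$ for all $U\in(\R^d)^{\otimes m}$. For orthogonal projections $P_1,\dots,P_t$ on $(\R^d)^{\otimes m}$, the tensor $T=\E\,P_1\mathbf Y\otimes\dots\otimes P_t\mathbf Y$ satisfies $\|T\|^2\le\prod_i(\rank P_i)^{1/2}$.
\end{lemma}

\begin{proof}
Write $U=\sum_aU_a\otimes e_a$ and $f_a=\ip{Y_1\otimes\dots\otimes Y_{m-1},U_a}$. Integrating over $Y_m$, then using Minkowski's inequality and induction on $m$, we get
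\[
 \E\ip{\mathbf Y,U}^t\le\E\Big(\sum_af_a^2\Big)^{t/2}\le\Big(\sum_a(\E f_a^t)^{2/t}\Big)^{t/2}\le\|U\|^t .
\]
For an independent copy $\mathbf Y'$ we have $\|T\|^2=\E\prod_i\ip{\mathbf Y\otimes\mathbf Y',P_i}$. Apply H\"older's inequality and the first part with $2m$ factors. The Frobenius norm of $P_i$ is $(\rank P_i)^{1/2}$.
\end{proof}

\subsection{A scale of norms}

Suppose that Theorem~\ref{thm:cert} fails for some $t$ and $\gamma$. Then for each even $\nu\ge t$ there are a dimension $d=d_\nu$, a random vector $Y$ and a degree-$\nu$ pseudoexpectation with $\E\,q_t(Y)>\nu d^\gamma$. Since $\E\,q_t(Y)\le\|\E Y^{\otimes t}\|\le d^{t/4}$, we have $d_\nu\to\infty$.

From now on all objects are sequences indexed by $\nu$, and constants do not depend on $\nu$. Fix a nonprincipal ultrafilter on the indices. Limits are taken along it, and statements are required to hold on a set that belongs to it. The \emph{exponent} of a real sequence $a$ is
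\[
 [a]=\lim_\nu\frac{\log|a_\nu|}{\log d_\nu}\in[-\infty,\infty].
\]
Constant factors and powers of $\log d$ do not affect exponents.

A \emph{polynomial vector} is a polynomial map $u:\R^d\to(\R^d)^{\otimes m}$ in the variable $v$, where $m$ and the degree are constants and the coefficients are at most $d^{O(1)}$ in absolute value. Any fixed polynomial expression in such vectors has a pseudoexpectation for all large $\nu$, of size at most $d^{O(1)}$. For $\beta\ge0$ define
\[
 N_\beta(u)=\sup_{r,P}\ \frac{\big[\pE\|Pu^{\otimes r}\|^2\big]-\beta\,[\rank P]}{2r},
\]
where $r\ge1$ is a constant and $P$ is a nonzero orthogonal projection. If $b=d^{O(1)}$ is the sum of the absolute values of the coefficients of $u$, then $\pE\|u\|^{2r}\le b^{2r}$. So $N_\beta(u)<\infty$.

\begin{lemma}\label{lem:norms}
For polynomial vectors $u,u_1,\dots,u_t$:
\begin{enumerate}
\item[(a)] If $u$ takes values in a subspace $V$, then $\frac12[\pE\|u\|^2]\le N_\beta(u)+\frac\beta2[\dim V]$.
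\item[(b)] $N_\beta(Qu^{\otimes r})\le rN_\beta(u)$ for every orthogonal projection $Q$.
\item[(c)] $\big[\,\|\pE\,u_1\otimes\dots\otimes u_t\|\,\big]\le\sum_iN_{1/2}(u_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $r=1$ and let $P$ project onto $V$.

For (b), note that $P(Qu^{\otimes r})^{\otimes r'}=Lu^{\otimes rr'}$, where $L=PQ^{\otimes r'}$ is a contraction of rank at most $\rank P$. Hence $L^\top L\preceq P'$ for a projection $P'$ of the same rank as $P$, and $\pE\|Lu^{\otimes rr'}\|^2\le\pE\|P'u^{\otimes rr'}\|^2$.

For (c), let $\rho_i=\pE(u_iu_i^\top)^{\otimes t/2}$, with eigenvalues $e_1\ge e_2\ge\dots\ge0$. Choose $j$ maximizing $\sqrt j\,e_j$, and call the maximum $\omega$. Then $\|\rho_i\|^2\le\omega^2\cdot O(\log d)$. The projection $P$ onto the top $j$ eigenvectors has $\pE\|Pu_i^{\otimes t/2}\|^2\ge je_j=\omega\sqrt j$. It follows that
\[
 [\,\|\rho_i\|\,]\le[\omega]\le tN_{1/2}(u_i).
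\]
Let $\pE_2=\pE\otimes\pE$ act on polynomials in two copies $v,v'$ of the variable. It is nonnegative on squares of constant degree, since its moment matrix is a Kronecker square. Put $f_i=\ip{u_i(v),u_i(v')}$, so that $\pE_2f_i^t=\|\rho_i\|^2$. For even $t$, the form $\frac1t\sum_iy_i^t-\prod_iy_i$ is a sum of squares \cite{Hur91}. Substituting $y_i=f_i/b_i$ and letting $b_i$ decrease to $\|\rho_i\|^{2/t}$ gives
\[
 \|\pE\,u_1\otimes\dots\otimes u_t\|^2=\pE_2\prod_if_i\le\prod_i\|\rho_i\|^{2/t}.
\]
Taking exponents proves (c).
\end{proof}

\subsection{Raising the parameter in one factor}

A \emph{configuration} consists of a constant $m$, subspaces $V_1,\dots,V_t\subseteq(\R^d)^{\otimes m}$, and polynomial vectors $u_i$ with values in $V_i$. Its tensor $T$ is the one in Lemma~\ref{lem:tensor}, with $P_i$ the projection onto $V_i$. We put
\[
 \val=\big[\pE\ip{T,u_1\otimes\dots\otimes u_t}\big],\qquad\delta_i=\frac{[\dim V_i]}m\in[0,1],
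\]
and we require $\val>-\infty$. By Cauchy--Schwarz and Lemma~\ref{lem:norms}(a), the numbers $[\,\|T\|\,]$ and $N_\beta(u_i)$ are then finite. Lemma~\ref{lem:tensor} says that
\begin{equation}\label{eq:null}
 \frac{[\,\|T\|^2]}m\le\frac12\sum_i\delta_i .
\end{equation}
For nonnegative parameters, the \emph{potential} of the configuration is
\[
 \Phi(\beta;\beta_1,\dots,\beta_t)=\frac1m\Big(\val-\beta\,[\,\|T\|^2]-\sum_iN_{\beta_i}(u_i)\Big).
\]

\begin{lemma}\label{lem:step}
For every configuration, all $\beta,\beta_2,\dots,\beta_t\ge0$ and all $h,\xi>0$, there is a configuration, written with primes, such that $\delta_j'=\delta_j$ for $j\ge2$ and
\[
 \Phi'(\beta;\beta+h,\beta_2,\dots,\beta_t)\ \ge\ \Phi(\beta;\beta,\beta_2,\dots,\beta_t)+h\delta_1'-\tfrac h2\delta_1-\xi .
\]
The same holds with any other factor in the role of the first.
\end{lemma}

\begin{proof}
View $T$ as a linear map $A:V_2\otimes\dots\otimes V_t\to V_1$. Put $w=u_2\otimes\dots\otimes u_t$ and $z=Aw$. Then $z$ is a polynomial vector, and $\val=[\pE\ip{u_1,z}]$.

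\emph{Step 1: making the singular values equal.} Split $V_1$ according to the left singular vectors of $A$. Put the singular values below $d^{-B}$ in one block, where $B$ is a constant, and group the others into $O(\log d)$ dyadic blocks. If $Q$ ranges over the projections onto the blocks, then $\pE\ip{u_1,z}=\sum_Q\pE\ip{Qu_1,Qz}$. The first block contributes at most $d^{-B}(\pE\|u_1\|^2\,\pE\|w\|^2)^{1/2}$ in absolute value, which has exponent less than $\val$ if $B$ is large. So the largest term from a dyadic block has exponent at least $\val$.

Replace $V_1$ by that block and $u_1$ by $Qu_1$. This does not decrease $\val$. It does not increase $\|T\|$, $\delta_1$ or, by Lemma~\ref{lem:norms}(b), $N_\beta(u_1)$. It therefore suffices to prove the lemma for the new configuration. So we may assume that $A$ has $D=\dim V_1$ singular values, all in some interval $[a/2,a]$. In particular $[\,\|T\|^2]=2[a]+[D]$.

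\emph{Step 2: projecting a power of $z$.} Put $N=N_{\beta+h}(z)$. Both $u_1$ and $z$ take values in $V_1$. By Cauchy--Schwarz and Lemma~\ref{lem:norms}(a),
\begin{equation}\label{eq:cs}
 \val\le N_\beta(u_1)+N+\big(\beta+\tfrac h2\big)[D].
\end{equation}
So $N$ is finite. Choose $r$ and a projection $P$, of rank $D'$, such that
\[
 \big[\pE\|Pz^{\otimes r}\|^2\big]\ge2rN+(\beta+h)[D']-r\xi .
\]
We may assume that the range of $P$ lies in $V_1^{\otimes r}$. Indeed, projecting the range into that space does not increase the rank and does not decrease the left side. Define the new configuration by
\[
 m'=rm,\qquad V_1'=\operatorname{range}P,\qquad u_1'=Pz^{\otimes r},\qquad
 V_j'=V_j^{\otimes r},\quad u_j'=u_j^{\otimes r}\quad(j\ge2).
\]
Its tensor $T'$ is the map $PA^{\otimes r}$. Hence $\ip{T',u_1'\otimes\dots\otimes u_t'}=\|Pz^{\otimes r}\|^2$ and $\|T'\|^2\le a^{2r}D'$. Together with Lemma~\ref{lem:norms}(b), this gives
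\begin{align*}
 \val'&\ge2rN+(\beta+h)[D']-r\xi,\\
 [\,\|T'\|^2]&\le r\big([\,\|T\|^2]-[D]\big)+[D'],\\
 N_{\beta+h}(u_1')&\le rN .
\end{align*}
Combining these three bounds and then using \eqref{eq:cs},
\begin{align*}
 \val'-\beta[\,\|T'\|^2]-N_{\beta+h}(u_1')
 &\ge r\big(N+\beta[D]-\beta[\,\|T\|^2]\big)+h[D']-r\xi\\
 &\ge r\big(\val-\beta[\,\|T\|^2]-N_\beta(u_1)\big)-\tfrac h2r[D]+h[D']-r\xi .
\end{align*}
For $j\ge2$ we have $N_{\beta_j}(u_j')\le rN_{\beta_j}(u_j)$ and $\delta_j'=\delta_j$. Dividing by $rm$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cert}}

Start from $m=1$, $V_i=\R^d$ and $u_i=v$. Here $\val\ge\gamma$, and $N_0(v)\le0$ because $\pE\|Pv^{\otimes r}\|^2\le1$. So $\Phi(0;0,\dots,0)\ge\gamma$.

Fix a positive integer $p$ and put $h=1/(2p)$. A \emph{round} raises all $t+1$ parameters from $\beta$ to $\beta+h$, as follows. First apply Lemma~\ref{lem:step} to each of the $t$ factors in turn. If $\delta_i$ and $\delta_i'$ are the values before and after, the potential changes by at least $\sum_i(h\delta_i'-\frac h2\delta_i)-t\xi$. Then raise the first parameter. By \eqref{eq:null}, this costs at most $\frac h2\sum_i\delta_i'$. So one round decreases the potential by at most
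\[
 \frac h2\sum_i(\delta_i-\delta_i')+t\xi .
\]
Over $p$ rounds the first term telescopes to at most $ht/2$. The final configuration therefore has
\[
 \Phi\big(\tfrac12;\tfrac12,\dots,\tfrac12\big)\ge\gamma-\frac t{4p}-pt\xi ,
\]
which is positive if we choose $p$ large and then $\xi$ small. But Lemma~\ref{lem:norms}(c) gives $\val\le\frac12[\,\|T\|^2]+\sum_iN_{1/2}(u_i)$ for every configuration, so this potential is at most $0$. The contradiction proves the theorem. \qed

\end{document}
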